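\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{open}[theorem]{Open problem}
\numberwithin{equation}{section}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cS}{\mathcal S}

\title[Uniqueness of limits at infinity on groups]{Uniqueness of limits at infinity for functions of finite energy on finitely presented groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The known theorems on uniqueness of limits at infinity for Sobolev and BV functions on general metric measure spaces assume a doubling measure and a Poincar\'e inequality at all scales. We show that on cocompact spaces topology alone can replace these large-scale assumptions. If $G$ is a one-ended finitely presented group with $H^2(G,\Z G)=0$, for instance if $G$ is simply connected at infinity, then every function of finite energy on $G$ converges at infinity. Equivalently, the first $L^2$-Betti number of $G$ vanishes. No assumption on duality, curvature or torsion is made. Consequently, for $1\le p\le 2$, each homogeneous $p$-Sobolev function on a cocompact $G$-space with a local Poincar\'e inequality has one and the same limit along $p$-almost every infinite curve. The range of $p$ is sharp.
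\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Uniqueness of limits at infinity}\

We start from a theorem of Koskela and Nguyen \cite{KN23}. Let $X$ be a doubling metric measure space with a $p$-Poincar\'e inequality and an annular chain condition. Then each $f\in\dot N^{1,p}(X)$ determines a constant $c_f$ with
\begin{equation}\label{eq:unique}
\lim_{t\to+\infty}f(\gamma(t))=c_f\quad\text{for $p$-a.e.\ infinite curve $\gamma$.}
\end{equation}
Lahti and Nguyen \cite{LN24} extended this to functions of bounded variation. For Sobolev functions the existence of the limit is automatic, so the content of \eqref{eq:unique} is that the limit does not depend on the curve.

A doubling measure grows polynomially. These theorems therefore do not apply to the universal cover of a compact space unless its fundamental group is virtually nilpotent. On other covers \eqref{eq:unique} can fail, as it does on trees and on the hyperbolic plane. The first of these is disconnected at infinity, and the second has an essential loop at infinity. This suggests the following question.

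\begin{question}\label{q}
On the universal cover of a compact space, can uniqueness of limits for functions of finite energy fail without a topological obstruction at infinity?
\end{question}

Our main theorem says that it cannot. A function $u$ on a group $G$ with finite generating set $\mathsf S$ has \emph{finite energy} if $\sum_{g\in G,\,s\in\mathsf S}|u(g)-u(gs)|^2<+\infty$. Loops at infinity are detected by $H^2(G,\Z G)$, which vanishes when $G$ is simply connected at infinity \cite{GM85}.

\begin{theorem}\label{thm:main}
Let $G$ be finitely presented, or more generally of type ${\rm FP}_2$. Suppose that $G$ has one end and that $H^2(G,\Z G)=0$. Then for every function $u$ of finite energy on $G$, the limit $\lim_{g\to\infty}u(g)$ exists and is finite. Equivalently, $b_1^{(2)}(G)=0$.
\end{theorem}

On metric measure spaces we need only a local assumption: for each ball $B$ there are constants $C$ and $\lambda$, which may depend on $B$, such that
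\begin{equation}\label{eq:PI}
\int_B|f-f_B|^p\,d\mu\le C\int_{\lambda B}\rho^p\,d\mu
\end{equation}
whenever $\rho$ is an upper gradient of a locally integrable $f$. This holds on Riemannian manifolds. More generally it holds under doubling and a $p$-Poincar\'e inequality at bounded scales \cite{HK00}.

\begin{theorem}\label{thm:mms}
Let $1\le p\le2$ and let $(X,d,\mu)$ be a proper metric measure space satisfying \eqref{eq:PI}. Suppose that a group as in Theorem \ref{thm:main} acts properly and cocompactly on $X$ by measure preserving isometries. Then \eqref{eq:unique} holds for every $f\in\dot N^{1,p}(X)$.
\end{theorem}

Section \ref{sec:ex} shows that the bound $p\le2$, both topological hypotheses and the group action are needed.

\subsection{The first $L^2$-Betti number}\

\begin{corollary}\label{cor}
\begin{enumerate}
\item The first $L^2$-Betti number vanishes for every one-ended finitely presented group that is simply connected at infinity, and for every duality group of dimension at least three.
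\item A one-ended finitely presented group of deficiency at least two has $H^2(G,\Z G)\ne0$.
\item If the fundamental group of a closed oriented smooth $4$-manifold $M$ is as in Theorem \ref{thm:main}, then $\chi(M)\ge|{\rm sign}(M)|$.
\end{enumerate}
\end{corollary}

Fundamental groups of closed aspherical manifolds are duality groups, so (1) contains the degree one case of the Singer conjecture in all dimensions $n\ge3$. Earlier cases include pinched negative curvature \cite{DX84}, K\"ahler manifolds \cite{Gr89}, $3$-manifolds \cite{LL95} and right-angled Coxeter groups in low dimensions \cite{DO01}. The closest result we know of is the recent proof of the Singer conjecture for aspherical Poincar\'e complexes of dimension four \cite{OA26}. We do not use that result and have not compared its proof with ours. Theorem \ref{thm:main} shows that in degree one neither duality nor finite dimension plays any role.

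The proof goes as follows. From a nonconstant harmonic function of finite energy we build a continuum $Y$ on which $G$ acts as a convergence group. The hypothesis on $H^2$ implies that any two points of $Y$ are separated by arbitrarily small sets. We then show that cut points of $Y$ do not accumulate. Finally, we magnify the small separating sets and obtain a cut point in a place where there can be none.

Several ideas are borrowed. Boundaries defined by functions of finite energy appear, for hyperbolic spaces, in \cite{BK15}. Connectedness of cutsets is in \cite{BB99}, and for the Mazurkiewicz distance see \cite{BBS16}. Cut points were first obtained by magnification in \cite{BM91}, and were turned into measured foliations by Bowditch \cite{Bo99} and Levitt \cite{Le98}. The customary next step is the Rips machine, which requires a restriction on torsion. We replace it by a flux estimate and a bound on the cost in the sense of \cite{Ga02}. Poisson processes were used to bound cost in \cite{AM22}.

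The argument depends on $p\le2$, and we leave the following undecided.

\begin{open}
Let $G$ be of type ${\rm FP}_k$ with $H^i(G,\Z G)=0$ for all $i\le k$. Does Theorem \ref{thm:mms} hold for all $p\le k$?
\end{open}

\section{Preliminaries}

Our notation on metric measure spaces follows \cite{LN24}. Balls have finite positive measure, and $\dot N^{1,p}(X)$ consists of the locally integrable functions with an upper gradient in $L^p$. Infinite curves are unbounded and are parametrized by arc length on $[0,+\infty)$. Throughout Sections 2 and 3, the group $G$ is as in Theorem \ref{thm:main}.

\subsection{Cochains and walls}
Since $G$ is of type ${\rm FP}_2$, it is the deck group of a covering $\mathbb X$ of a finite simplicial $2$-complex, where $\mathbb X$ is connected and $H_1(\mathbb X;\Z)=0$. Let $V$ be the vertex set of $\mathbb X$ and fix $o\in V$. A subset of $V$ is \emph{connected} if the graph it spans is connected. We use three facts about integer cochains.
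\begin{enumerate}
\item[(X1)] Every $1$-cocycle is a coboundary.
\item[(X2)] A finitely supported $1$-cocycle is $\delta u$ for a finitely supported $u$.
\item[(X3)] If $\alpha$ is a $1$-cochain and $\delta\alpha$ is finitely supported, then $\delta\alpha=\delta\beta$ for a finitely supported $\beta$.
\end{enumerate}
Property (X2) holds because $G$ has one end. For (X3), extend the chain complex $C_*(\mathbb X)$ to a free resolution. For $i\le2$, ${\rm Hom}_G(C_i,\Z G)$ is the group of finitely supported $i$-cochains. The cochain $\delta\alpha$ vanishes on $2$-cycles, so it defines a class in $H^2(G,\Z G)=0$.

The \emph{wall} $W(A)$ of $A\subset V$ is the set of edges with exactly one endpoint in $A$. Each triangle contains zero or two of these edges. Two edges are \emph{adjacent} if they lie in a common triangle, and components of a set of edges refer to this relation. The restriction of $\delta\chi_A$ to a component of $W(A)$ is a cocycle.

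\begin{lemma}\label{lem:wall}
If $A$ and $V\setminus A$ are connected, then so is $W(A)$.
\end{lemma}
\begin{proof}
The cocycle of a component equals $\delta u$ by (X1). The function $u$ is constant on $A$ and on $V\setminus A$, so the component is the whole wall.
\end{proof}

For $1$-cochains, $\langle\alpha,\beta\rangle$ is the sum of $\alpha\beta$ over all unoriented edges. A function $h$ is harmonic when $\langle\delta u,\delta h\rangle=0$ for all finitely supported $u$.

\begin{lemma}\label{lem:flux}
There is a nondecreasing function $\Phi:\{0,1,2,\dots\}\to[0,+\infty)$ with $\Phi(0)=0$ such that
\[
|\langle\alpha,\delta h\rangle|\le\Phi(\#\,{\rm supp}\,\delta\alpha)
\]
for every harmonic $h:V\to[0,1]$ and every finitely supported $1$-cochain $\alpha$ with values in $\{0,\pm1\}$. In particular, all components of $W(\{h>1/2\})$ are infinite.
\end{lemma}
\begin{proof}
If $\beta$ is finitely supported and $\delta\beta=\delta\alpha$, then (X2) gives $|\langle\alpha,\delta h\rangle|=|\langle\beta,\delta h\rangle|\le\|\beta\|_1$. So it suffices to bound the least such $\|\beta\|_1$ when $\#\,{\rm supp}\,\delta\alpha\le k$.

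Suppose that this least norm tends to infinity along a sequence $\alpha_n$. Along a subsequence, $\delta\alpha_n=\sum_{i=1}^mg_{n,i}c_i$, where the $c_i$ are fixed finitely supported cochains and $g_{n,i}^{-1}g_{n,j}\to\infty$ for $i\ne j$. Any pointwise limit of $g_{n,i}^{-1}\alpha_n$ has coboundary $c_i$. By (X3), $c_i=\delta\beta_i$ with $\beta_i$ finitely supported. The cochains $\sum_ig_{n,i}\beta_i$ have bounded norm, a contradiction.

For the last statement, apply $\Phi(0)=0$ to the cocycle of a finite component.
\end{proof}

\subsection{Functions of finite energy}\label{sec:energy}
A function $\phi$ on $V$ has finite energy if $\delta\phi\in\ell^2$. Its oscillations over the triangles $\Delta$ are then square summable. For two such functions,
\begin{equation}\label{eq:cross}
\iint\#\{\Delta:\Delta\text{ contains edges of }W(\{\phi>t\})\text{ and }W(\{\psi>s\})\}\,dt\,ds
=\sum_\Delta\osc_\Delta\phi\,\osc_\Delta\psi<+\infty.
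\end{equation}

We need the following standard facts about a locally finite connected graph with a free cofinite action of an infinite group $H$; see \cite{BV97} and \cite[Chapters 9 and 10]{LP16}. The graph has a nonconstant harmonic function of finite energy if and only if $b_1^{(2)}(H)>0$. If the graph is transient, then $\|\phi\|_\infty\le C\|\delta\phi\|_2$ for finitely supported $\phi$. The Royden decomposition therefore writes each function of finite energy as a harmonic function of finite energy plus a function tending to zero at infinity. Hence, in the transient case, $b_1^{(2)}(H)=0$ exactly when all functions of finite energy converge at infinity.

By Varopoulos' theorem a recurrent group is virtually $\Z^k$ with $k\le2$. Our hypotheses exclude these groups. So $G$ is transient, and the two conclusions of Theorem \ref{thm:main} are equivalent.

Consider an $H$-invariant random graph whose vertices are located at elements of $H$. Its \emph{vertex density} is the expected number of vertices at the identity. Its \emph{edge density} is half the expected sum of their degrees.

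\begin{lemma}\label{lem:cost}
Let $H$ be infinite. Suppose that such a graph is connected, has a vertex at each element of $H$, has finite vertex density $a$, and has edge density at most $a+\eta$. Then $b_1^{(2)}(H)\le\eta$.
\end{lemma}
\begin{proof}
Choose at random one root among the vertices at each element. Let every other vertex choose an edge leading closer to the set of roots. The chosen edges have density $a-1$. Contracting them gives an invariant connected graph on $H$ with edge density at most $1+\eta$. So $H$ has cost at most $1+\eta$, and $b_1^{(2)}(H)\le{\rm cost}(H)-1$ by \cite[Corollaire 3.23]{Ga02}.
\end{proof}

\subsection{Convergence groups}
A group acts on a compact metric space $Y$ as a \emph{convergence group} if every sequence of distinct elements has a subsequence $g_n$, and there are $x,x^-\in Y$, such that $g_n\to x$ locally uniformly on $Y\setminus\{x^-\}$. The points $x$ that occur form the \emph{limit set}. Every closed invariant set with at least two points contains the limit set. We use two theorems of Tukia; see \cite[Section 2]{Tu94} and \cite[Theorem 3A]{Tu98}.
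\begin{enumerate}
\item[(T1)] A convergence group with at least three limit points fixes no point and contains a nonabelian free group.
\item[(T2)] If the stabilizer of $c\in Y$ has an infinite subgroup that is not virtually cyclic, then $c$ is parabolic and hence not conical. That is, $g_nc\to x$ for every sequence as above, even when $c=x^-$.
\end{enumerate}

\section{Proof of Theorem \ref{thm:main}}

Assume, for a contradiction, that $V$ carries a nonconstant harmonic function $f_0$ of finite energy.

\subsection{The boundary}

\begin{lemma}\label{lem:monotone}
There is $f:V\to[0,1]$ of finite energy such that $\{f=0\}$ and $\{f=1\}$ are infinite and $W(\{f>t\})$ is connected for every $t\in(0,1)\setminus f(V)$.
\end{lemma}
\begin{proof}
Normalize so that $f_0(v_0)<0$ and $f_0(v_1)>1$ for two vertices $v_0,v_1$. For $0<t<1$, let $B_t$ be the component of $v_1$ in $\{f_0>t\}$. Let $A_t$ be the complement of the component of $v_0$ in $V\setminus B_t$. Then $A_t$ decreases with $t$, both $A_t$ and its complement are connected, and $W(A_t)\subset W(\{f_0>t\})$.

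Put $f=\int_0^1\chi_{A_t}\,dt$. Then $|\delta f|\le|\delta f_0|$, and $\{f>t\}=A_t$ for $t\notin f(V)$, so Lemma \ref{lem:wall} applies. We have $f=0$ on the component of $v_0$ in $\{f_0<0\}$ and $f=1$ on the component of $v_1$ in $\{f_0>1\}$. Both components are infinite by the maximum principle.
\end{proof}

\begin{proposition}\label{prop:boundary}
There is a metric $d$ on $V$ whose completion $\ol V=V\cup Y$ is compact, in which every vertex is isolated, and which has the following properties.
\begin{enumerate}
\item The lengths of edges tend to zero at infinity, $G$ acts on $\ol V$ by homeomorphisms, and $Y$ is connected with more than one point.
\item Any two vertices in a ball $B(x,r)$ are joined by a path in $B(x,3r)$.
\item The algebra $\mathcal A$ of continuous functions of finite energy is dense in $C(\ol V)$.
\item For each $\eps>0$, $\diam g^{-1}\big(\ol V\setminus B(go,\eps)\big)\to0$ as $g\to\infty$. Thus $G$ is a convergence group on $Y$, and the limit set of a subgroup $H$ is $\ol{Ho}\cap Y$.
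\item There is an equivariant family $(\omega_v)_{v\in V}$ of probability measures on $Y$, with full support and no atoms, such that $v\mapsto\omega_v(S)$ is harmonic for each Borel set $S$ and $\omega_v\to\delta_x$ weakly as $v\to x\in Y$.
\end{enumerate}
\end{proposition}
\begin{proof}
List the translates of $f$ as $f_1,f_2,\dots$, and fix a bijection $\kappa:V\to\{1,\frac12,\frac13,\dots\}$. Define
\[
\varrho(v,w)=|\kappa(v)-\kappa(w)|+\sum_i2^{-i}|f_i(v)-f_i(w)|.
\]
Let $d(v,w)$ be the infimum of the $\varrho$-diameters of the paths from $v$ to $w$. Then $d\ge\varrho$, a connected set has the same diameter in both metrics, and (2) holds. Each $g\in G$ is uniformly continuous for $\varrho$, hence for $d$.

We show that $d$ is totally bounded. Given $\eps>0$, take $m$ with $2^{-m}<\eps$. For each $i\le m$, choose finitely many levels of $f_i$ that cut $[0,1]$ into intervals shorter than $\eps$. By Lemma \ref{lem:monotone} and \eqref{eq:cross}, for almost every choice the corresponding walls are connected and only finitely many triangles contain edges of two of them. Let $F\subset V$ be a finite set containing these triangles and $\{\kappa\ge\eps\}$.

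Delete $F$ and all edges of these walls from the graph. Each remaining component has diameter at most $3\eps$, and it contains a neighbour of $F$ or an endpoint of a wall edge. Once we discard the edges of triangles that meet $F$, each wall falls into finitely many components. The endpoints on one side of such a component are connected in the remaining graph, because the third edge of a triangle containing two of its edges lies in none of the walls. So the remaining graph has finitely many components, and $\ol V$ is compact.

Edges become short at infinity and $G$ has one end, so $Y$ is connected. Since $f$ takes the values $0$ and $1$ on $Y$, we obtain (1).

For (3), let $x\in Y$ and $\eps>0$. Take $\phi=(\eps-\sum_{i\le m}|f_i-f_i(x)|)_+$, redefined as zero on $\{\kappa\ge\eps\}$. By (2), all vertices near $x$ lie in one component $C$ of $\{\phi>0\}$, and $\phi\chi_C$ is continuous on $\ol V$. This function has finite energy, is positive at $x$, and has support of diameter at most $4\eps$. So $\mathcal A$ separates points, and the Stone--Weierstrass theorem applies.

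For (4), let $g_no\to x\in Y$ and let $Q\subset\ol V\setminus\{x\}$ be compact. By (2) there is a connected $C\subset V$ with $o\in C$, $Q\subset\ol C$ and $x\notin\ol C$. By (3) there is $\phi\in\mathcal A$ that vanishes on $C$ and equals $1$ near $x$. Fix $i$ and put $\psi_n=f_i\circ g_n^{-1}$. For $0<t<1$, the wall $W(\{\psi_n>t\})$ meets the $g_n$-image of a fixed finite path from $\{f_i=0\}$ to $\{f_i=1\}$. For large $n$ we have $\phi=1$ on this image. If $t$ lies between two values of $\psi_n$ on $C$, the wall also contains an edge of $C$. Since almost every wall is connected, the sum of $\osc_\Delta\phi$ over the triangles along it is then at least $1$. Integrating in $t$ gives
\[
\osc_C\psi_n\le\sum_\Delta\osc_\Delta\psi_n\,\osc_\Delta\phi .
\]
The right side tends to zero, because translates of an $\ell^2$ function converge weakly to zero. Also $g_n^{-1}C$ leaves every finite set. So $\diam g_n^{-1}C\to0$, which proves (4).

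By (3), the Royden decomposition and the maximum principle, each continuous function on $Y$ has a unique continuous harmonic extension to $\ol V$. This defines $\omega_v$ and gives all of (5) except the absence of atoms. Since $V$ has finitely many orbits, $\omega_v(\{x\})$ attains a maximum over all pairs $(v,x)$. For the maximizing $x$, the harmonic function $v\mapsto\omega_v(\{x\})$ is constant. It tends to zero at the other points of $Y$, so it vanishes.
\end{proof}

\begin{lemma}\label{lem:small}
Let $a,b\in Y$ be distinct. There are closed sets $\Sigma_n\subset Y\setminus\{a,b\}$ decreasing to a single point, and functions $u_n:Y\to\{0,1\}$ that are continuous off $\Sigma_n$, with $u_n(a)\ne u_n(b)$.
\end{lemma}
\begin{proof}
For $w:V\to\Z$, let $\Sigma(w)\subset Y$ be the accumulation set of ${\rm supp}\,\delta w$. By Proposition \ref{prop:boundary}(2), $w$ extends to a locally constant function on $\ol V\setminus\Sigma(w)$.

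Take $\phi\in\mathcal A$ with $\phi(a)<\phi(b)$, and take a countable dense subset of $\mathcal A$. By \eqref{eq:cross} we can choose $t\in(\phi(a),\phi(b))$ and a sequence of pairs $(\psi_n,s_n)$ with two properties. Each member of the dense subset occurs with a dense set of levels $s_n$. For each $n$, only finitely many triangles contain edges of both $W=W(\{\phi>t\})$ and $W(\{\psi_n>s_n\})$.

Put $w_0=\chi_{\{\phi>t\}}$. Suppose that $w_{n-1}$ is defined, that all but finitely many edges of ${\rm supp}\,\delta w_{n-1}$ lie in $W$, and that $w_{n-1}(a)\ne w_{n-1}(b)$. Let $\alpha$ be the restriction of $\delta w_{n-1}$ to the edges inside $\{\psi_n>s_n\}$. Then $\delta\alpha$ is finitely supported. By (X3) and (X1), $\alpha$ agrees with some $\delta w'$ off a finite set. With $w''=w_{n-1}-w'$ we get
\[
\Sigma(w')\subset\Sigma(w_{n-1})\cap\{\psi_n\ge s_n\},\qquad
\Sigma(w'')\subset\Sigma(w_{n-1})\cap\{\psi_n\le s_n\}.
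\]
One of $w',w''$ distinguishes $a$ from $b$; call it $w_n$. The sets $\Sigma_n=\Sigma(w_n)$ are nonempty because $Y$ is connected, and they decrease to a point. Let $u_n$ be the indicator of $\{x\in Y\setminus\Sigma_n:w_n(x)=w_n(a)\}$.
\end{proof}

We do not know that $Y$ is locally connected, so the limit point in this lemma need not separate $a$ from $b$. The rest of the proof gets around this difficulty.

\subsection{Cut points}
A \emph{side} is an open set $S\subset Y$ such that $\partial S$ is a single point and $S^*:=Y\setminus\ol S$ is nonempty. We call $\partial S$ a \emph{cut point}, and we say that it \emph{separates} the points of $S$ from those of $S^*$. Since $Y$ is connected, $S^*$ is also a side and $\ol S$ is connected.

If $\partial T\in S$ and $\partial S\in T^*$, then the connected set $\ol T$ lies in $S$. In that case the open set $S\setminus\ol T$ is nonempty, so $\omega_v(T)<\omega_v(S)$. Any two sides with different boundary points are in this position after suitable stars are applied. Hence for each vertex $v$, at most one point bounds a side of $\omega_v$-measure $1/2$. If it exists, we call it the \emph{tie point} of $v$.

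For $v,w\in V$ define
\[
\cS(v,w)=\{S\text{ a side}:\omega_v(S)<\tfrac12<\omega_w(S)\},\qquad
\Lambda(v,w)=\{\partial S:S\in\cS(v,w)\}.
\]
If $S,T\in\cS(v,w)$, then $S\cap T$ and $S^*\cap T^*$ are nonempty. So when $\partial S\neq\partial T$, one of the two sides contains the closure of the other. We write $\partial S<\partial T$ if $\ol T\subset S$. This does not depend on the choice of $S$ and $T$, because a side does not contain its own boundary point. It orders $\Lambda(v,w)$ linearly, and $\Lambda(w,v)$ is the same set in reverse order. For an edge $e=vw$ we write $\Lambda_e$ for this set. For $J\subset Y$, let $N(J)$ be the number of edges $e$ with $J\subset\Lambda_e$.

\begin{lemma}\label{lem:order}
\begin{enumerate}
\item Let $y<y'$ in $\Lambda(v,w)$ and let $R$ be a side with $y\in R^*$ and $y'\in R$. Then $R\in\cS(v,w)$ and $y<\partial R<y'$. Thus the points between $y$ and $y'$ are exactly those that separate them.
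\item The set $\Lambda(u;v,w)=\{\partial S:S\in\cS(u,v)\cap\cS(u,w)\}$ is an initial segment of both $\Lambda(u,v)$ and $\Lambda(u,w)$. The sets $\Lambda(u;v,w)$ and $\Lambda(v;u,w)$ share at most one point, and they cover $\Lambda(u,v)$ except for at most one point.
\item If $J\subset\Lambda_e$ has at least four points, then $N(J)<+\infty$.
\item There is $c_0>0$ such that $\omega_w(R)-\omega_v(R)\ge c_0$ whenever $e=vw$ is an edge with $\#\Lambda_e\ge2$ and $R\in\cS(v,w)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $S,T\in\cS(v,w)$ represent $y,y'$, then connectedness of $\ol R$ and $\ol{R^*}$ gives $T\subset R\subset S$.

(2) The number $\omega_w(S)$ strictly decreases along $\Lambda(u,v)$, and $w$ has at most one tie point.

(3) Take $y<z<z'<y'$ in $J$, and take sides $R,R'$ representing $z,z'$. By (1), any edge whose set $\Lambda$ contains $J$ has endpoints $v,w$ with $\omega_v(R^*)>1/2$ and $\omega_w(R')>1/2$. An accumulation point of such edges would lie in $\ol{R^*}\cap\ol{R'}=\emptyset$.

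(4) Fix two members of $\cS(v,w)$ with different boundary points. One of them, say $S$, is comparable with $R$. Then $\omega_w(R)-\omega_v(R)\ge\min\{\omega_w(S)-\frac12,\frac12-\omega_v(S)\}$. There are finitely many orbits of edges.
\end{proof}

\subsection{Cut points do not accumulate}

\begin{proposition}\label{prop:finite}
Any two cut points are separated by only finitely many points.
\end{proposition}
\begin{proof}
By Proposition \ref{prop:boundary}(5), any two cut points belong to some $\Lambda(v,w)$. By parts (1) and (2) of Lemma \ref{lem:order}, it is enough to prove that each $\Lambda_e$ is finite. Suppose that this fails.

\emph{Step 1: an invariant length.} An \emph{interval} is a convex subset of some $\Lambda_e$. For an interval $I$, let $\ell_k(I)$ be the largest number of disjoint nonempty intervals $J\subset I$ with $N(J)\le k$. By Lemma \ref{lem:order}(1), this number depends only on the set $I$, and it is $G$-invariant.

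We check that it is finite. Let $J_1<\dots<J_m$ be such intervals in $\Lambda_e$. Let $R_i$ represent a point of $J_i$, and put $h_i(v)=\omega_v(R_i)$, so that $h_1>h_2>\cdots$. Suppose that $h_{i-1}-\frac12$ and $h_{i+1}-\frac12$ have the same sign at each vertex within $k+2$ steps of $e$. By Lemma \ref{lem:flux}, more than $k$ edges of $W(\{h_{i-1}>1/2\})$ lie in this neighbourhood. Each of them contributes to $N(J_i)$, which is impossible. At a given vertex the sign changes at most twice as $i$ grows, so $m$ is bounded.

If $I$ is divided into intervals $I_1<I_2$, then $0\le\ell_k(I)-\ell_k(I_1)-\ell_k(I_2)\le1$. By Lemma \ref{lem:order}(3), $\max_e\ell_k(\Lambda_e)\to+\infty$. Let $\nu$ be the limit of $\ell_k/\max_e\ell_k(\Lambda_e)$ along a free ultrafilter. Then $\nu$ is invariant and finitely additive, it vanishes on points, and $\nu_e:=\nu(\Lambda_e)$ satisfies $\max_e\nu_e=1$. On an oriented edge, we give $y\in\Lambda_e$ the \emph{coordinate} $\nu(\{y'<y\})$.

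\emph{Step 2: the coordinates are dense in $[0,\nu_e]$.} Otherwise, for one of the two orientations, there is an interval $I$ without last point all of whose tails have length at least some $m>0$. Here a tail is a nonempty final segment. The tails define a germ, and we say that an edge $e'$ \emph{carries} the germ if $\Lambda_{e'}$ contains a tail. By Lemma \ref{lem:order}(2), a triangle with one carrying edge has a second one.

Let $E$ be a component of the set of carrying edges. If $E$ were finite, all its edges would contain a common tail. For a side $R$ at an inner point of this tail, $E$ would be a finite component of $W(\{v:\omega_v(R)>1/2\})$. So $E$ is infinite by Lemma \ref{lem:flux}.

Each edge carries at most $2/m$ translates of the germ. Hence the group $K$ preserving both the germ and $E$ has finitely many orbits on the connected set $E$. So $K$ is infinite and finitely generated. Take a tail $I'$ so short that each generator, and each inverse of a generator, maps it to a tail of $I$. If $gI'\subsetneq I'$, then $g$ has infinite order and $I'\subset\Lambda_{g^{-n}e}$ for all $n\ge0$. This contradicts $N(I')<+\infty$. Therefore $KI'=I'$, which contradicts $N(I')<+\infty$ again.

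\emph{Step 3: strips and leaves.} Attach the real segment $(0,\nu_e)$ to each edge $e$. In a triangle $uvw$, put $l_u=\nu(\Lambda(u;v,w))$. Then $\nu_{uv}=l_u+l_v$. So the segment of $uv$ has a \emph{division point} at distance $l_u$ from $u$, and we identify the parts of the segments of $uv$ and $uw$ at distance less than $l_u$ from $u$. Cut points with coordinates in these parts correspond to themselves.

Let $J\subset(0,\nu_e)$ be a nonempty open interval. In a triangle containing $e$, either $J$ is identified with an interval on another edge, or $J$ contains the division point. In the second case we call the triangle a \emph{gate}. The \emph{strip} of $J$ consists of all intervals obtained from $J$ by successive identifications, and its gates are the gates of its members.

All members of a strip contain the coordinates of the same infinite set of cut points. So a strip has at most one member on each edge, and it is finite by Lemma \ref{lem:order}(3). Let $R$ be a side at an inner point of this set. Orient each edge $vw$ of the strip so that $R\in\cS(v,w)$, and let $\alpha$ be $1$ on these oriented edges and $0$ on the remaining edges. Then $\delta\alpha$ is supported on the gates. Lemmas \ref{lem:flux} and \ref{lem:order}(4) give
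\begin{equation}\label{eq:gates}
c_0\,\#\{\text{members of the strip}\}\le\Phi(\#\{\text{gates of the strip}\}).
\end{equation}
In particular every strip has a gate.

The \emph{leaf} of a point of $(0,\nu_e)$ is its class under the identifications. It meets each segment at most once. A leaf is \emph{regular} if it contains no division point, and all but countably many leaves are regular. A regular leaf is infinite, since otherwise a thin strip around it would have no gate. So there are finitely many orbits of finite leaves, and they cut each segment into finitely many open intervals. We call these intervals \emph{blocks}.

Two blocks are \emph{neighbours} if a triangle identifies a subinterval of one with a subinterval of the other. Let $U$ be a component of the resulting locally finite graph, and let $H\le G$ be its stabilizer. Then $H$ acts freely and cofinitely on $U$, so it is infinite and finitely generated.

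\emph{Step 4: $b_1^{(2)}(H)>0$.} Let $t$ be a point of a regular leaf in a block of $U$ on the edge $vw$. Let $R^-\supset R^+$ in $\cS(v,w)$ have coordinates on either side of $t$. For each edge $v'w'$ of the leaf, suitably oriented, $\cS(v',w')$ contains a side $R$ with $R^-\supset R\supset R^+$. Hence $\omega_{w'}(R^-)>1/2>\omega_{v'}(R^+)$, and the leaf accumulates only in $\ol{R^-}\setminus R^+$.

Three regular points in one block give three disjoint sets of this form. So $H$ has at least three limit points. By (T1), $H$ is nonamenable and therefore transient. If $\phi\in\mathcal A$ separates two of its limit points, then $g\mapsto\phi(go)$ has finite energy on $H$ and does not converge. The claim follows from Section \ref{sec:energy}.

\emph{Step 5: $b_1^{(2)}(H)=0$.} Lebesgue measure on the blocks defines an $H$-invariant $\sigma$-finite measure on the set of regular leaves in $U$. Select leaves by a Poisson process of intensity $\lambda$. In each block, the points of the selected leaves form a Poisson process of intensity $\lambda$. These points will be the vertices of a random graph, together with one extra vertex in each block that contains none. Locate the blocks equivariantly at elements of $H$. We add three kinds of edges, making all choices invariantly at random.

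First, we span each selected leaf by a tree. Call two of its points $j$-equivalent if they coincide or if the intervals of radius $1/j$ around them are members of one strip. These relations have finite classes, increase with $j$, and exhaust the leaf. Joining the classes step by step gives an increasing sequence of forests with finite components, whose union is the required tree. By mass transport, the density of these edges is at most the vertex density.

Second, call the interval between two consecutive Poisson points of a block a \emph{gap}. All members of the strip of a gap are gaps bounded by the same two leaves. For each such strip we add just one edge between these two leaves. After this, all vertices in a block are connected to each other.

Third, we join any two neighbouring blocks that are not met by a common selected leaf. The graph is now connected. The density of the edges of the third kind tends to zero as $\lambda\to+\infty$.

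It remains to count the strips of gaps. Each division point lies in at most one gap. By mass transport, the strips with more than $k$ gates have density at most $C/k$, where $C$ does not depend on $\lambda$. By \eqref{eq:gates}, any other strip has at most $\Phi(k)/c_0$ members, and one of them contains a division point $s$. The leaf of $s$ is infinite, because $s$ lies in a block. So there is $\eta_k>0$ such that the strip of any interval around $s$ shorter than $\eta_k$ has more than $\Phi(k)/c_0$ members. There are finitely many orbits of such points $s$, and the probability that $s$ lies in a gap of length at least $\eta_k$ tends to zero as $\lambda\to+\infty$.

Taking first $k$ and then $\lambda$ large, we obtain $b_1^{(2)}(H)=0$ from Lemma \ref{lem:cost}. This contradicts Step 4.
\end{proof}

\subsection{A piece that no point separates}
If $Y$ has no cut points, put $Z=Y$ and $H=G$, call every edge \emph{active}, and go directly to the definition of $L$ after Lemma \ref{lem:piece}.

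Otherwise $Y$ has at least two cut points by (T1). By Proposition \ref{prop:finite} there are distinct cut points $a,b$ that no point separates. Let $Z$ be the closed set of points that are separated neither from $a$ nor from $b$. No point separates two points of $Z$, and any two points of $Z$ determine it in the same way as $a$ and $b$ do. Thus distinct translates of $Z$ share at most one point. Let $H$ be the stabilizer of $Z$.

A \emph{branch} of $Z$ at $c\in Z$ is a side $S$ with $\partial S=c$ and $S\cap Z=\emptyset$. Branches at different points are disjoint, and a finite union of branches at $c$ is a branch. For a cut point $c\in Z$, let $B_c$ be the union of all branches at $c$, and put
\[
V_c=\{v\in V:\omega_v(B_c)>1/2\}.
\]
These sets are nonempty and pairwise disjoint. A vertex is \emph{central} if it lies in none of them. An edge is \emph{active} unless both its endpoints lie in the same $V_c$.

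\begin{lemma}\label{lem:piece}
The group $H$ has finitely many orbits of active edges. Moreover, for each $\eps>0$ there are only finitely many pairs $(e,c)$ with $e\in W(V_c)$ and $e\not\subset B(c,\eps)$.
\end{lemma}
\begin{proof}
Let $Z',Z''$ be distinct translates of $Z$. We claim that $Z'$ has a branch $S'$ with $Z''\subset\ol{S'}$. Choose a cut point $x\in Z''\setminus Z'$, and consider the sides that contain $x$ and miss $Z'$. Such sides exist, and by Proposition \ref{prop:finite} they have finitely many boundary points. Choose one, $S'$, whose closure is contained in no other. If $\partial S'\notin Z'$, then some side containing $\partial S'$ misses $Z'$, and that side contains $\ol{S'}$. So $\partial S'\in Z'$, and the claim follows. Let $S''$ be the corresponding branch of $Z''$.

If $Z'\cap Z''=\emptyset$, then $\ol{(S')^*}\subset S''$. Hence $\omega_v(S')+\omega_v(S'')>1$, and no vertex is central for both translates. If $Z'\cap Z''=\{c\}$, then $\partial S'=c$ and $(S')^*$ is a branch of $Z''$. This has two consequences.
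\begin{itemize}
\item If $v$ is central for two translates, then both contain the tie point of $v$.
\item The sets $Y\setminus(B'_c\cup\{c\})$, for the various translates $Z'$ through $c$, are disjoint. So a given vertex lies outside $V'_c$ for at most two of these translates.
\end{itemize}
Now let $e=vw$ be active for $Z'$. Either $v$ is central for $Z'$, or $v\in V_c'$ and $w\notin V'_c$ for some $c$. In the second case, $c$ is the tie point of $w$ or belongs to $\Lambda_e$, which is finite by the proof of Proposition \ref{prop:finite}. So $e$ is active for only finitely many translates. This proves the first assertion.

An edge lies in at most two of the walls $W(V_c)$. So the pairs $(e,c)$ form finitely many $H$-orbits, and the stabilizer $H_c$ acts cofinitely on $W(V_c)$. By Lemma \ref{lem:flux} this wall is infinite, and hence so is $H_c$.

Suppose that $\langle g\rangle$ has finite index in $H_c$, and let $F$ be a set of representatives for its orbits on $W(V_c)$. Restrict $\delta\chi_{V_c}$ to $\bigcup_{|i|\le n}g^iF$. The coboundaries of these cochains have supports of bounded size. But their pairing with the coboundary of $v\mapsto\omega_v(B_c)$ grows linearly in $n$, contrary to Lemma \ref{lem:flux}. So $H_c$ is not virtually cyclic. By (T2), $d(gc,go)\to0$ as $g\to\infty$, and the second assertion follows.
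\end{proof}

In both cases let $L$ be the limit set of $H$. It is the accumulation set of the active edges, and $L\subset Z$. When there are cut points, $L$ contains all cut points in $Z$ and hence the infinite orbit $H_ab$. So $L$ is always infinite.

Assign to each endpoint $v$ of an active edge a set $Q_v\subset L$ of three points, equivariantly under $H$. For an active edge $e=vw$, put $Q_e=Q_v\cup Q_w$. Given $u:L\to\{0,1\}$, say that $e$ is \emph{split} if $u$ takes each value at least twice on $Q_e$. If $e$ is not split, let $u(e)$ be the majority value. Two unsplit edges with a common vertex have the same value.

If $u$ is continuous at $x\in L$, then all active edges close enough to $x$ are unsplit and have the value $u(x)$. Indeed, as $e\to x$, all but at most one of the points of $Q_e$ tend to $x$, by the convergence property.

\begin{lemma}\label{lem:chain}
Let $O$ be an open neighbourhood in $\ol V$ of a point $x\in L$. There is a neighbourhood $O'$ of $x$ with the following property. If $u:L\to\{0,1\}$ is continuous on $L\cap O$ and has no split edge in $O$, then $u$ is constant on $L\cap O'$.
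\end{lemma}
\begin{proof}
Take $\eps$ with $B(x,3\eps)\subset O$. Let $F$ be the finite set of edges in the exceptional pairs of Lemma \ref{lem:piece}. The walls $W(V_c)$ have no finite components, so only finitely many edges lie in finite components of the sets $W(V_c)\setminus F$. Choose a neighbourhood $O''\subset B(x,\eps)$ of $x$ that avoids these edges and $F$.

If $e\in W(V_c)$ lies in $O''$, then $c\in O$, and an infinite chain of adjacent edges of $W(V_c)$ runs inside $O$ from $e$ to $c$. Hence $u(e)=u(c)$.

Choose an open $O'$ whose vertices can be joined within $O''$, and let $x'\in L\cap O'$. There is a path in $O''$ that begins with an active edge of value $u(x)$ and ends with an active edge of value $u(x')$. Two consecutive active edges on this path either share a vertex or belong to the same $W(V_c)$. So they have the same value, and $u(x)=u(x')$.
\end{proof}

\begin{proposition}\label{prop:zoom}
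There are $\zeta\in Y$ and a nonconstant continuous function $u:L\setminus\{\zeta\}\to\{0,1\}$.
\end{proposition}
\begin{proof}
Fix a finite set $E_0$ of representatives for the active edges. Say that $g\in H$ is \emph{marked} for $u$ if $ge$ is split for some $e\in E_0$.

Consider sequences of functions $u_n:L\to\{0,1\}$ that are continuous off balls $B(\zeta_n,\eta_n)$, where $\zeta_n\in Y$ and $\eta_n\to0$. Call such a sequence \emph{controlled} if for each $\eps>0$ there is a finite set that, for all large $n$, contains every $g$ that is marked for $u_n$ and satisfies $d(go,\zeta_n)\ge\eps$. By Lemma \ref{lem:chain}, a controlled sequence has a subsequence along which $\zeta_n\to\zeta$ and $u_n$ converges on $L\setminus\{\zeta\}$ to a continuous function.

Apply Lemma \ref{lem:small} to two points of $L$. If the resulting sequence is controlled, we are done. If it is not, then along a subsequence there are marked elements $g_n\to\infty$ with $d(g_no,\zeta_n)\ge\eps$. By Proposition \ref{prop:boundary}(4), $u_n\circ g_n$ is again a sequence of the kind considered, and the identity is marked for each of its terms.

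We shall translate further to make the sequence controlled while keeping the identity marked. This suffices. Some fixed $Q_e$ then contains two points of each value, and at most one point of $Q_e$ equals $\zeta$, so the limit is nonconstant.

From now on balls are taken in $Y$. We use the following observation.
\begin{enumerate}
\item[$(*)$] Let $g_m$ be distinct, let $\zeta_m\to\zeta$, and suppose that $\diam g_m^{-1}B(\zeta_m,\eps)\le\eps<\diam Y$. Then $g_mo$ has no accumulation point in $B(\zeta,\eps)$.
\end{enumerate}
Otherwise Proposition \ref{prop:boundary}(4) would cover the connected space $Y$ by a set of diameter at most $\eps$ and a set of arbitrarily small diameter.

Put $\eps_j=2^{-j-2}\diam Y$. We shall choose finite sets $F_j\subset H$. A \emph{$j$-move at $\zeta$} is an element $g\in H\setminus F_j$ with $d(go,\zeta)\ge2\eps_j$. It acts on $Y$ by $g^{-1}$, and it replaces $(u,\zeta)$ by $(u\circ g,g^{-1}\zeta)$. We arrange by induction on $j$ that:
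\begin{enumerate}
\item[(a)] A composition of moves of types at most $j$ that begins with a $j$-move at $\zeta$ maps $B(\zeta,\eps_j)$ into the ball of radius $\eps_j/2$ about the image of $\zeta$.
\item[(b)] For each $\eps>0$ there is $\eta>0$ such that every composition of moves of types at most $j$, starting at any $\zeta$, maps $B(\zeta,\eta)$ into the ball of radius $\eps$ about the image of $\zeta$.
\end{enumerate}
The empty composition is allowed in (b). Given (b) for $j-1$, let $\eta$ correspond to $\eps_j/2$. By Proposition \ref{prop:boundary}(4), we can choose $F_j$ so that each $j$-move maps $B(\zeta,\eps_j)$ to a set of diameter less than $\eta$. This gives (a).

It suffices to prove (b) for compositions that begin with a $j$-move. If it failed, there would be distinct such compositions $g_m^{-1}$, starting at points $\zeta_m\to\zeta$, that are not equicontinuous at $\zeta$. By (a) and $(*)$, the points $g_mo$ stay away from $\zeta$. Proposition \ref{prop:boundary}(4) then gives a contradiction.

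Fix $j$. By (b), for large $n$ any composition of moves of types at most $j$ keeps the discontinuities of $u_n$ in the ball of radius $\eps_j$ about the current point. Start from such a pair $(u_n,\zeta_n)$, and perform moves of types at most $j$ by marked elements for as long as possible. The identity remains marked.

We claim that this process stops. Otherwise let $i$ be the largest type that occurs infinitely often. After discarding an initial part, we may assume that the process starts at $(u,\zeta)$ with an $i$-move and uses no larger type. Let $g_m$ be the product of the moves before the $(m+1)$-st $i$-move. By (a), the composition between two of these stages shrinks a ball of the connected space $Y$. So it is not the identity, and the $g_m$ are distinct. They are all marked for $u$. Therefore each accumulation point of $g_mo$ is a discontinuity of $u$ and lies in $B(\zeta,\eps_i)$. This contradicts (a) and $(*)$.

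When the process stops at a pair $(u,\zeta)$, each marked $g$ with $d(go,\zeta)\ge2\eps_i$ lies in $F_i$, for every $i\le j$. Letting $j\to+\infty$ gives the required controlled sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $u$ and $\zeta$ from Proposition \ref{prop:zoom}. If $Y$ has no cut points, then $L=Y$ and $\zeta$ is a cut point, which is absurd.

Otherwise put $u(\zeta)=0$ and define $\tilde u:V\to\{0,1\}$ as follows. On $V_c$ it equals $u(c)$. At a central vertex it equals the value of $u$ at a nearest point of $L$. Note that $\tilde u$ is constant along inactive edges.

A point of $Y\setminus L$ has a neighbourhood without active edges, so $\tilde u$ is constant near it by Proposition \ref{prop:boundary}(2). Now let $x\in L\setminus\{\zeta\}$. By Lemma \ref{lem:piece}, $\tilde u=u(x)$ at both endpoints of every active edge close to $x$. Such edges exist arbitrarily close to $x$. By Proposition \ref{prop:boundary}(2) again, $\tilde u=u(x)$ near $x$.

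Thus $u$ extends to a continuous function from $Y\setminus\{\zeta\}$ to $\{0,1\}$. So $\zeta$ separates two points of $L\subset Z$, which contradicts the definition of $Z$.

Hence $f_0$ does not exist and $b_1^{(2)}(G)=0$. The theorem follows from Section \ref{sec:energy}.
\end{proof}

\section{Proofs of Theorem \ref{thm:mms} and Corollary \ref{cor}}

\subsection{Proof of Theorem \ref{thm:mms}}
Let $\rho\in L^p(X)$ be an upper gradient of $f$. Choose a ball $B$ whose translates cover $X$, and a ball $B'$ containing $B$ and $sB$ for all generators $s$. Put $u(g)=f_{gB}$. By \eqref{eq:PI},
\[
|u(g)-u(gs)|^p+\int_{gB}|f-u(g)|^p\,d\mu\le C\int_{g(\lambda B')}\rho^p\,d\mu .
\]
The balls $g(\lambda B')$ have bounded overlap, so the right side is summable over $g$. Since $p\le2$, the function $u$ has finite energy. By Theorem \ref{thm:main}, $u(g)\to c_f$ for some $c_f\in\mathbb R$.

For each $k\ge1$ we have $|u(g)-c_f|<1/(2k)$ for all but finitely many $g$. Chebyshev's inequality then shows that $\{|f-c_f|>1/k\}$ is contained in a Borel set $E_k$ of finite measure. Hence $p$-a.e.\ infinite curve $\gamma$ satisfies
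\[
\int_\gamma(\rho+\chi_{E_k})\,ds<+\infty\quad\text{for all }k.
\]
Along such a curve $f$ has a limit. The curve spends only finite time in each $E_k$, so the limit is $c_f$.\qed

\subsection{Proof of Corollary \ref{cor}}
Simple connectivity at infinity gives $H^2(G,\Z G)=0$ by \cite{GM85}. A duality group of dimension $n$ is of type ${\rm FP}$ and has $H^i(G,\Z G)=0$ for $i\ne n$. For $n\ge3$ it therefore satisfies the hypotheses of Theorem \ref{thm:main}. This proves (1).

Part (2) follows from the inequality ${\rm def}(G)\le1+b_1^{(2)}(G)$. For (3), Poincar\'e duality gives $\chi(M)=b_2^{(2)}(\widetilde M)-2b_1^{(2)}(\widetilde M)=b_2^{(2)}(\widetilde M)$. Atiyah's $L^2$-signature theorem gives $|{\rm sign}(M)|\le b_2^{(2)}(\widetilde M)$. For these facts see \cite[Section 7.3]{Lu02}.\qed

\section{Examples}\label{sec:ex}

\begin{example}
Theorem \ref{thm:mms} fails for every $p>2$. Without the hypothesis on $H^2$, it fails for every $p>1$.
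\end{example}
\begin{proof}
Let $f$ be a Euclidean coordinate function in the ball model of $\mathbb H^n$. At distance $r$ from the origin its gradient is $O(e^{-r})$, so $f\in\dot N^{1,p}(\mathbb H^n)$ for $p>n-1$. By H\"older's inequality, the radial rays that start on the sphere $r=1$ and end in a given nonempty open subset of the boundary have positive $p$-modulus. Hence \eqref{eq:unique} fails. Cocompact lattices acting on $\mathbb H^3$ satisfy the hypotheses of Theorem \ref{thm:main}, and those acting on $\mathbb H^2$ are one-ended and finitely presented.
\end{proof}

\begin{example}
The hypothesis of one end is needed.
\end{example}
\begin{proof}
A free group of rank two has $H^2(G,\Z G)=0$. On its Cayley tree, the indicator of one side of an edge has finite energy and does not converge.
\end{proof}

\begin{example}
The group action cannot be replaced by bounded geometry, even for manifolds diffeomorphic to $\mathbb R^n$.
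\end{example}
\begin{proof}
For each $n\ge3$, Anderson \cite{An85} constructed a complete simply connected $n$-manifold of pinched negative curvature with nonzero $L^2$ harmonic $1$-forms. Their primitives are nonconstant harmonic functions of finite energy, and by the maximum principle they do not converge at infinity.
\end{proof}

\end{document}
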